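\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{paralist}
\usepackage{mathrsfs,amssymb,amsmath}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\set}[2]{\{#1 \mid #2\}}
\newcommand{\seq}[2]{\langle #1 \mid #2\rangle}
\newcommand{\sub}{\subseteq}
\newcommand{\el}{\prec}
\newcommand{\rest}{\mathbin{\restriction}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\otp}{\mathrm{otp}}
\newcommand{\code}{\mathrm{code}}
\newcommand{\Val}{\mathrm{Val}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
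\newcommand{\bS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\PFA}{\mathsf{PFA}}
\newcommand{\MM}{\mathsf{MM}}
\newcommand{\MA}{\mathsf{MA}}
\newcommand{\OCA}{\mathsf{OCA}}
\newcommand{\RP}{\mathsf{RP}}
\newcommand{\GMP}{\mathsf{GMP}}
\newcommand{\TP}{\mathsf{TP}}
\newcommand{\AP}{\mathsf{AP}}
\newcommand{\CC}{\mathsf{CC}}
\newcommand{\wKH}{\mathsf{wKH}}

\begin{document}

\title[Compactness principles in ccc extensions]{Compactness principles in ccc extensions of models of $\MM$ and $\PFA$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Martin's Maximum implies that the guessing model principle, $\GMP$, holds in every ccc forcing extension. In particular, under Martin's Maximum no ccc forcing, of any size, adds an $\omega_2$-Aronszajn tree or a weak Kurepa tree.

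Neither conclusion follows from the Proper Forcing Axiom. We prove that under $\PFA$ there is a ccc forcing adding a (weak) Kurepa tree if and only if Chang's Conjecture fails, and that $\PFA$ is consistent with the existence of a ccc forcing adding an $\omega_2$-Aronszajn tree. On the other hand, $\PFA$ does imply that the approachability property at $\omega_2$ fails in every ccc extension, so the new tree is never special.
\end{abstract}

\keywords{Martin's Maximum; $\PFA$; the tree property; weak Kurepa Hypothesis; indestructibility; guessing models; Chang's Conjecture}
\subjclass[2020]{03E57, 03E35, 03E05}
\maketitle

\tableofcontents

\section{Introduction}

The Proper Forcing Axiom, $\PFA$, implies that there are no $\omega_2$-Aronszajn trees and no weak Kurepa trees. Both facts follow from the \emph{guessing model principle}, $\GMP$, which Viale and Weiss \cite{VW} derived from $\PFA$. The forcing axiom itself is destroyed by a single Cohen real. We ask whether these consequences survive \emph{every} ccc forcing.

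The following results are closest to this question.

\begin{itemize}
\item Honzik, Lambie-Hanson and Stejskalov\'a \cite{HLS} proved that $\GMP$ survives adding any number of Cohen reals, and that under $\GMP$ no $\sigma$-centered forcing adds a weak Kurepa tree. They asked whether their results extend to all ccc forcings.
\item Lambie-Hanson and Stejskalov\'a \cite{LS} built a model of $\GMP$ in which forcing with a Suslin tree adds a Kurepa tree. So $\GMP$ alone is not enough. Their example says nothing about forcing axioms, which rule out Suslin trees.
\item Jensen and Schlechta \cite{JS} showed that no ccc forcing adds a Kurepa tree after the Levy collapse of a Mahlo cardinal. Mohammadpour \cite{Moh} obtained the analogous result for weak Kurepa trees with a different collapse. These theorems, like those on the tree property in \cite{Unger} and \cite{HS}, concern one particular generic extension.
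\end{itemize}

We answer the question both for Martin's Maximum, $\MM$, and for $\PFA$. The two answers are different.

\medskip

\textbf{Theorem.} {\it
\begin{enumerate}[(A)]
\item $\MM$ implies that $\GMP$ holds in every ccc forcing extension. In particular, it implies that no ccc forcing adds an $\omega_2$-Aronszajn tree or a weak Kurepa tree.
\item Under $\PFA$ the following are equivalent: Chang's Conjecture holds; no ccc forcing adds a weak Kurepa tree; no ccc forcing adds a Kurepa tree.
\item Every model of $\PFA$ has a forcing extension in which $\PFA$ holds and some ccc forcing adds an $\omega_2$-Aronszajn tree.
\item $\PFA$ implies that the approachability property at $\omega_2$ fails in every ccc forcing extension. In particular, it implies that no ccc forcing adds a special $\omega_2$-Aronszajn tree.
\end{enumerate}}

\medskip

For (A) we use only $\PFA$ and a stationary reflection principle, so $\PFA^+$ suffices as well. Since $\PFA$ is consistent with the failure of Chang's Conjecture (see Yoshinobu \cite{Y1,Y2}), part (B) shows that a ccc forcing can add a Kurepa tree over a model of $\PFA$.

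The proofs in \cite{HLS} turn a name into a ground model object which a guessing model can guess. This uses the structure of the forcing. An arbitrary ccc forcing $\P$ has no such structure, and $\P\cap M$ need not be a complete suborder of $\P$ when $M$ is a model of size $\omega_1$. We prove instead that, under $\PFA$, an approximated name meets a thin set from $M$ with nonzero Boolean value at each coordinate separately. Chang's Conjecture and stationary reflection are then used to pass from this weak conclusion to actual guessing.

The paper is organized as follows. Section \ref{sec:cover} proves the covering theorem just described. Sections \ref{sec:wKH}, \ref{sec:GMP} and \ref{sec:TP} prove (B), (A) and (C), respectively. Section \ref{sec:appl} contains (D) and a consequence for Martin's Axiom, and Section \ref{sec:open} lists some questions.

\subsection{Preliminaries}

A \emph{weak Kurepa tree} is a tree of height and size $\omega_1$ with at least $\omega_2$ cofinal branches. It is a \emph{Kurepa tree} if its levels are countable. We write $\wKH$ for the existence of a weak Kurepa tree, and $\TP(\omega_2)$ for the non-existence of $\omega_2$-Aronszajn trees.

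\begin{definition}
Let $\lambda\ge\omega_2$ be regular and $M\el H(\lambda)$. A subset $d$ of some $x\in M$ is \emph{$M$-approximated} if $d\cap z\in M$ for all countable $z\in M$. It is \emph{$M$-guessed} if $d\cap M=e\cap M$ for some $e\in M$. We call $M$ a \emph{guessing model} if every $M$-approximated set is $M$-guessed. $\GMP$ says that for each regular $\lambda\ge\omega_2$, the guessing models of size $\omega_1$ are stationary in $\mathscr P_{\omega_2}(H(\lambda))$.
\end{definition}

By a \emph{chain in $H(\chi)$} we mean a continuous $\in$-increasing sequence $\seq{N_i}{i<\omega_1}$ of countable elementary submodels of $H(\chi)$. Its union $M$ includes $\omega_1$, and every countable subset of $M$ is included in a countable element of $M$.

The reflection principle $\RP$ says that for every regular $\mu\ge\omega_2$ and every stationary $\mathcal S\sub[H(\mu)]^\omega$ there is a chain in $H(\mu)$ with $N_i\in\mathcal S$ for stationarily many $i$. It follows from $\MM$ and from $\PFA^+$ (see \cite{FMS} and \cite[Chapter 37]{Jech}).

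We use $\PFA$ through the following two consequences.

\begin{Fact}\label{f:PFA}
Assume $\PFA$.
\begin{enumerate}[(i)]
\item \textup{(Woodin \cite[proof of Theorem 2.53]{Woodin})} If $\Q$ is proper, $\chi$ is a large enough regular cardinal and $x\in H(\chi)$, then there are $M\el H(\chi)$ of size $\omega_1$ with $\omega_1\cup\{x,\Q\}\sub M$ and an $M$-generic filter, i.e.\ a filter on $\Q\cap M$ meeting all dense subsets of $\Q$ which lie in $M$.
\item \textup{(Todorcevic \cite{Tpart})} $\OCA$ holds: an open graph on a separable metrizable space either has an uncountable complete subgraph, or the space is a countable union of independent sets.
\end{enumerate}
\end{Fact}

Chang's Conjecture, $\CC$, says that every structure on $\omega_2$ in a countable language has an uncountable elementary substructure with countable intersection with $\omega_1$. We fix injections $\pi_\beta:\beta\to\omega_1$ for $\beta<\omega_2$, and recall a well-known reformulation.

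\begin{Fact}\label{f:CC}
$\CC$ holds if and only if every $e:[\omega_2]^2\to\omega_1$ is bounded on $[I]^2$ for some uncountable $I\sub\omega_2$.
\end{Fact}

\begin{proof}
The forward direction is clear. Conversely, given a Skolemized structure and $\alpha<\beta$, let $e(\alpha,\beta)$ bound the countable ordinals in the hull of $\set{\xi<\beta}{\pi_\beta(\xi)\le\pi_\beta(\alpha)}$. Suppose $e$ is bounded on $[I]^2$, where $\otp(I)=\omega_1$. Every finite subset of $I$ is included in one of these sets with $\alpha,\beta\in I$. So the hull of $I$ has countable intersection with $\omega_1$.
\end{proof}

\begin{Fact}[Moore {\cite[Section 5]{MooreL}}]\label{f:Moore}
There is $c:[\omega_1]^2\to\omega$ such that the following holds in every forcing extension preserving $\omega_1$: for all uncountable $I,J\sub\omega_1$ and $n<\omega$ there are $\xi\in I$ and $i\in J$ with $\xi<i$ and $c(\xi,i)=n$.
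\end{Fact}

Moore proves in $\ZFC$ that his function $\mathrm{osc}^*$ has this partition property. It is defined in an absolute way from an arbitrary ladder system on $\omega_1$, so his theorem applies to the same function in the extension.

Finally, let $\P$ be ccc and let $G$ be $\P$-generic. We use the following facts without comment. If $\P\in N\el H(\chi)$, then $N[G]\el H(\chi)^{V[G]}$ and $N[G]\cap V=N$. An infinite set of ground model elements in $V[G]$ is covered by a ground model set of the same size. If $q_i\le p$ for $i<\omega_1$, then some $q\le p$ forces that $q_i\in\dot G$ for uncountably many $i$.

\section{A covering property of names under $\PFA$}\label{sec:cover}

\subsection{Continuous chains with finite conditions}\label{sec:C}

We shall use the following forcing three times. It is a version of Baumgartner's forcing for adding a club, with decorations as in Neeman \cite{Neeman} and with finite sets of promises. Promises of this kind are familiar from work on Measuring, for instance \cite{AK}.

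Suppose we are given an uncountable set $A$, a set $K\sub A$, countable sets $x_k\sub A$ with $k\notin x_k$ for $k\in K$, and a family $\cB$ of subsets of $K$. Write $k\lhd l$ if $x_k\cup\{k\}\sub x_l$, and assume that this strict partial order is well-founded. Let $*$ be a new point which is $\lhd$-below all of $K$.

\begin{definition}
A condition in $\bC$ is a triple $(u,d,b)$, where
\begin{itemize}
\item $u\sub K$ is finite and linearly ordered by $\lhd$;
\item $d:u\cup\{*\}\to[A]^{<\omega}$, and $d(k)\sub x_l$ whenever $k\lhd l$ are in $u\cup\{*\}$;
\item $b\sub\cB$ is finite.
\end{itemize}
We set $(u',d',b')\le(u,d,b)$ if $u\sub u'$, $b\sub b'$, $d(k)\sub d'(k)$ for all $k\in u\cup\{*\}$, and $(u'\setminus u)\cap\bigcup b=\emptyset$.
\end{definition}

A \emph{selector} is a function $\Phi$ which assigns to each finite $a\sub A$ a nonempty finite set $\Phi(a)\sub K$ such that $a\sub x_k$ for all $k\in\Phi(a)$.

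\begin{lemma}\label{lm:C}
Let $N$ be a countable elementary submodel of a large enough $H(\chi')$ containing these objects, and let $k\in K$ satisfy $x_k=N\cap A$. Assume:
\begin{enumerate}[(a)]
\item no member of $\cB\cap N$ contains $k$ or any $l\rhd k$;
\item for every selector $\Phi\in N$ and every finite $b\sub\cB$ there is a finite $a\sub N\cap A$ with $\Phi(a)\cap\bigcup b=\emptyset$.
\end{enumerate}
Then every condition in $\bC\cap N$ has an $(N,\bC)$-generic extension whose first coordinate contains $k$.
\end{lemma}

\begin{proof}
By (a), we can add $k$ to any condition in $N$. So let $D\in N$ be dense and open, and let $r=(u,d,b)\in D$ with $k\in u$. It suffices to find a member of $D\cap N$ compatible with $r$.

The sets $\bar u=\set{l\in u}{l\lhd k}$ and $\bar d=d\rest(\bar u\cup\{*\})$ are in $N$. For each finite $a\sub N\cap A$, the condition $r$ witnesses that there is $(u_a,d_a,b_a)\in D$ such that $\bar u$ is a proper initial segment of $u_a$, $\bar d\sub d_a$, and $a\sub x_l$ for all $l\in u_a\setminus\bar u$. By elementarity, a function in $N$ chooses such a condition for every finite $a\sub A$.

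Apply (b) to $b$ and the selector $\Phi(a)=u_a\setminus\bar u$. For the resulting $a$, the triple $(u\cup u_a,d\cup d_a,b\cup b_a)$ is a condition. It extends $r$ by the choice of $a$, and it extends $(u_a,d_a,b_a)$ by (a).
\end{proof}

\begin{remark}\label{rm:U}
In our applications, any given condition and any $\alpha\in A$ can be put into a model to which the lemma applies. So it is dense to have $\alpha\in x_k$ for some $k\in u$. Let $U$ be the union of the first coordinates of a generic filter. Then $\bigcup_{k\in U}x_k=A$, and $U\cap B$ is finite for all $B\in\cB$.

The sequence $\seq{x_k}{k\in U}$ is continuous. Indeed, if $k\in u$ and $\alpha\in x_k$, we can put $\alpha$ into $d(l)$, where $l$ is the predecessor of $k$ in $u\cup\{*\}$. Then $\alpha\in x_{l'}$ for every $l'\in U$ above $l$. Proper initial segments of $U$ are countable, so $U$ has order type $\omega_1$ if $A$ remains uncountable. The same holds for an $M$-generic filter as in Fact \ref{f:PFA}, with $A\cap M$ and $\cB\cap M$ in place of $A$ and $\cB$.
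\end{remark}

\subsection{Tame models}

For $R\sub X\times X$, let $R(y)=\set{v}{(y,v)\in R}$.

\begin{definition}
Let $N\el H(\chi)$ be countable, $X\in N$ and $R\sub X\times X$. We do not assume that $R\in N$.
\begin{enumerate}
\item $N$ is \emph{$R$-closed} if $R(y)\cap N\ne\emptyset$ for all $y\in X\cap N$.
\item $N$ is \emph{$R$-bounded} if there is $S:X\to[X]^{\le\omega}$ in $N$ such that $R(y)\cap S(y)\neq\emptyset$ for all $y\in X\cap N$.
\item $N$ is \emph{$R$-tame} if it is $R$-bounded or not $R$-closed.
\end{enumerate}
A model $M\el H(\chi)$ is \emph{tame for $X$} if it is the union of a chain $\seq{N_i}{i<\omega_1}$ in $H(\chi)$ such that $X\in N_0$ and, for every $R\sub X\times X$ in $M$, all but finitely many $N_i$ are $R$-tame.
\end{definition}

If $R\in N$, then $N$ is $R$-tame by elementarity. So the definition restricts only those $N_i$ which come before $R$ appears.

\begin{lemma}\label{lm:tame}
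Assume $\PFA$. For all regular $\chi\ge\omega_2$ and $X,x\in H(\chi)$ there is $M\el H(\chi)$ which contains $x$ and is tame for $X$.
\end{lemma}

\begin{proof}
Let $A=H(\chi)$, let $K$ be the set of countable elementary submodels of $H(\chi)$ containing $X$, and let $x_k=k$. Let $\cB$ consist of the sets
\[
\set{k\in K}{k\text{ is not $R$-tame}},\qquad R\sub X\times X.
\]
By Fact \ref{f:PFA} and Remark \ref{rm:U}, it suffices to verify the hypotheses of Lemma \ref{lm:C} for every countable $N\el H(\chi')$ containing these objects, with $N\cap H(\chi)$ as the new point. Clause (a) follows from the observation before the lemma.

For (b), fix a selector $\Phi\in N$ and a finite set $\mathcal R$ of relations on $X$. Below, $T$ ranges over functions $[X]^{<\omega}\to[X]^{\le\omega}$ in $N$, and $a$ ranges over finite subsets of $X\cap N$. Say that $a$ \emph{escapes $R$ over $T$} if $R(y)\cap T(a)=\emptyset$ for some $y\in a$. Call $\mathcal E\sub\mathcal R$ \emph{escaping} if for every $T$ some $a$ escapes all members of $\mathcal E$ over $T$.

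The empty set is escaping, so there is a maximal escaping set $\mathcal E$. For each $R\in\mathcal R\setminus\mathcal E$ choose a function witnessing that $\mathcal E\cup\{R\}$ is not escaping, and let $T$ be the pointwise union of these functions. Then for every $a$:
\begin{equation}\label{eq:esc}
\begin{gathered}
\text{if $a$ escapes all members of $\mathcal E$ over $T$,}\\
\text{then it escapes no member of $\mathcal R\setminus\mathcal E$ over $T$.}
\end{gathered}
\end{equation}
Since $T\in H(\chi)$, we can define in $N$ the function $T'(a)=X\cap\bigcup\Phi(\{a,T\})$. Choose $a$ which escapes all members of $\mathcal E$ over $T'$. We show that each $k\in\Phi(\{a,T\})$ is $R$-tame for all $R\in\mathcal R$. Note that $a,T\in k\sub N$ and $X\cap k\sub T'(a)$.

If $R\in\mathcal E$, then $R(y)\cap k=\emptyset$ for some $y\in a$, so $k$ is not $R$-closed. Now let $R\notin\mathcal E$ and $y\in X\cap k$. Then $T(a\cup\{y\})\sub X\cap k\sub T'(a)$, so $a\cup\{y\}$ escapes all members of $\mathcal E$ over $T$. By (\ref{eq:esc}), $R(y)\cap T(a\cup\{y\})\ne\emptyset$. The function $y\mapsto T(a\cup\{y\})$ is in $k$, so $k$ is $R$-bounded.
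\end{proof}

\subsection{A covering theorem}

From now on, $\chi$ is a regular cardinal which is large enough for the objects under discussion.

\begin{theorem}\label{th:cover}
Assume $\PFA$. Let $X=H(\kappa)$ for a regular $\kappa\ge\omega_2$, let $M\el H(\chi)$ be tame for $X$, and let $\P\in M$ be ccc. Suppose $p\in\P$ forces that $\dot d:X\cap M\to X\cap M$ and that $\dot d\rest x\in M[\dot G]$ for all countable $x\sub X$ in $M$. Then there is $S:X\to[X]^{\le\omega}$ in $M$ such that for every $y\in X\cap M$ some $q\le p$ forces $\dot d(y)\in S(y)$.
\end{theorem}

\begin{proof}
Let $\seq{N_i}{i<\omega_1}$ witness that $M$ is tame. For $y\in X\cap M$, let $\Val(y)$ be the set of values which extensions of $p$ force on $\dot d(y)$. It is a countable subset of $X\cap M$, so it is included in a countable set $a\in X\cap M$. Let $C$ be the club of limit $i<\omega_1$ such that for every $y\in X\cap N_i$ there is such an $a$ in $N_i$.

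Call $i$ \emph{good} if there is $S:X\to[X]^{\le\omega}$ in $N_i$ with $S(y)\cap\Val(y)\ne\emptyset$ for all $y\in X\cap N_i$.

\begin{claim}
For every $\delta<\omega_1$, all but finitely many $i\in C\cap\delta$ are good.
\end{claim}

\begin{proof}
Let $x=X\cap N_\delta$. Choose $q^*\le p$ and a name $\tau\in M$ for a function on $x$ such that $q^*\Vdash\dot d\rest x=\tau$. Let $x'$ be the set of countable elements of $x$. For $q\in\P$ put
\begin{align*}
U_q&=\set{(y,a)\in x\times x'}{q\Vdash\tau(y)\in a},\\
L_q&=\set{(y,a)\in x\times x'}{q\Vdash\tau(y)\notin a}.
\end{align*}
The pairs $(U_q,L_q)$ form a subspace of the Cantor space $\mathscr P(x\times x')^2$, and this subspace belongs to $M$. Join $(U,L)$ and $(U',L')$ by an edge if $U\cap L'$ or $U'\cap L$ is nonempty. This graph is open, and adjacent pairs come from incompatible conditions. By $\OCA$ and the ccc, the space is a countable union of independent sets. By elementarity, these sets can be taken in $M$.

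Pick one which contains $(U_{q^*},L_{q^*})$, and let $R$ be the union of the first coordinates of its members. Then
\[
R\in M,\qquad U_{q^*}\sub R\sub x\times x',\qquad R\cap L_{q^*}=\emptyset.
\]
Since $U_{q^*}\sub R$, the model $N_i$ is $R$-closed for each $i\in C\cap\delta$. So for all but finitely many such $i$ it is $R$-bounded, say by $S_0\in N_i$. Since $R\cap L_{q^*}=\emptyset$, every $a\in R(y)$ meets $\Val(y)$. Hence $S(y)=\bigcup\set{a\in S_0(y)}{a\text{ is countable}}$ witnesses that $i$ is good.
\end{proof}

It follows that all but finitely many $i\in C$ are good. By Fodor's lemma, a single $S\in M$ witnesses this for uncountably many $i$, and this $S$ is as required.
\end{proof}

We shall apply the theorem to functions whose values are new sets, as follows. Suppose $\P\in X$, and fix a well-ordering of $X$ in $M$. For $w\in H(\kappa)^{V[G]}$, let $\code(w)$ be the least name in $X$ whose interpretation is $w$. The function $\code$ belongs to $M[G]$, so $\code(w)\in X\cap M$ whenever $w\in M[G]$. Functions defined on a part of $X\cap M$ are extended by the value $0$.

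\section{Preservation of the negation of the weak Kurepa Hypothesis by ccc forcings}\label{sec:wKH}

\subsection{A preservation theorem}

\begin{lemma}\label{lm:omega1}
Assume $\PFA+\CC$. Let $M\el H(\chi)$ be tame for $X=H(\kappa)$, where $\kappa\ge\omega_2$ is regular. Let $\P\in X\cap M$ be ccc and $\lambda\in M\cap\kappa$. Then $\P$ forces that every $d:\omega_1\to\lambda$ whose proper initial segments are in $M[\dot G]$ is itself in $M[\dot G]$.
\end{lemma}

\begin{proof}
Suppose $p$ forces that $\dot d$ is a counterexample. We may assume that $\dot d\in X$ and $1_\P\Vdash\dot d:\omega_1\to\lambda$. Let $S\in M$ be given by Theorem \ref{th:cover} for the function $\delta\mapsto\code(\dot d\rest\delta)$. Let $\mathcal Y$ be the set of pairs $(q,\dot t)\in\P\times X$ such that $1_\P\Vdash\dot t:\omega_1\to\lambda$ and
\[
(\forall\delta<\omega_1)(\exists q'\le q)(\exists\tau\in S(\delta))\ \ q'\Vdash\dot t\rest\delta=\tau .
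\]
Then $\mathcal Y\in M$ and $(p,\dot d)\in\mathcal Y$.

Choose $(q_\alpha,\dot t_\alpha)\in\mathcal Y$ by recursion on $\alpha<\omega_2$ so that $q_\alpha\Vdash\dot t_\alpha\ne\dot t_\beta$ for all $\beta<\alpha$. The recursion cannot stop early. Otherwise $M$ would contain a maximal sequence of this kind of length less than $\omega_2$. All its terms would be in $M$, so $(p,\dot d)$ would extend it.

By the ccc, for $\beta<\alpha$ there is $e(\beta,\alpha)<\omega_1$ such that $q_\alpha$ forces $\dot t_\alpha$ and $\dot t_\beta$ to differ below $e(\beta,\alpha)$. By Fact \ref{f:CC}, $e$ is bounded by some $\delta<\omega_1$ on the pairs from an uncountable set $I$. For $\alpha\in I$, choose $q'_\alpha\le q_\alpha$ and $\tau_\alpha\in S(\delta)$ with $q'_\alpha\Vdash\dot t_\alpha\rest\delta=\tau_\alpha$. Uncountably many $\alpha$ have the same $\tau_\alpha$, and the corresponding $q'_\alpha$ are pairwise incompatible. This contradicts the ccc.
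\end{proof}

\begin{theorem}\label{th:wKH}
$\PFA+\CC$ implies that every ccc forcing forces $\neg\wKH$.
\end{theorem}

\begin{proof}
Given $\P$, use Lemma \ref{lm:tame} to find $M$ as in Lemma \ref{lm:omega1}, with $\lambda=\omega_1$. Let $T\in M[G]$ be a tree of height $\omega_1$ with underlying set $\omega_1$. View its cofinal branches as functions from levels to nodes. Their proper initial segments are in $M[G]$, so the branches are in $M[G]$, and there are at most $\omega_1$ of them. By the elementarity of $M[G]$, there is no weak Kurepa tree in $V[G]$.
\end{proof}

\subsection{Adding a Kurepa tree when Chang's Conjecture fails}

Under $\square_{\omega_1}$ a ccc forcing adds a Kurepa tree (Jensen; see \cite{JS}, and \cite{Vel} for a proof using Todorcevic's function $\rho$). The failure of $\CC$ is enough to add a strongly non-saturated Aronszajn tree by a ccc forcing \cite{KS}, but by \cite{JS} it is not enough in $\ZFC$ to add a Kurepa tree. We use $\PFA$ to improve a witness to $\neg\CC$ to a function which can replace $\rho$. The tool is a family of clubs with small intersections, in the spirit of Abraham and Shelah \cite{AS}.

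Throughout this subsection assume $\PFA+\neg\CC$. Fix $e_0:[\omega_2]^2\to\omega_1$ which is unbounded on the pairs from every uncountable set. For $\gamma<\omega_2$, let $F_\gamma$ be the club of limit $\nu<\omega_1$ such that $e_0(\alpha,\beta)<\nu$ whenever $\alpha<\beta<\gamma$ and $\pi_\gamma(\alpha),\pi_\gamma(\beta)<\nu$. We want clubs $E_\gamma\sub F_\gamma$ such that
\begin{equation}\label{eq:ad}
E_\beta\cap E_\gamma\cap e_0(\beta,\gamma)\text{ is finite whenever }\beta<\gamma.
\end{equation}

\begin{lemma}\label{lm:nocover}
Suppose $\eta\le\omega_2$, the sequence $\seq{E_\beta}{\beta<\eta}$ satisfies \textup{(\ref{eq:ad})}, and $x\sub\omega_1$ is countably infinite. Then every pairwise disjoint family of finite sets $b\sub\eta$ with $x\sub\bigcup_{\beta\in b}E_\beta$ is countable.
\end{lemma}

\begin{proof}
Fix a nonprincipal ultrafilter on $x$. Each such $b$ contains some $\beta$ with $E_\beta\cap x$ in the ultrafilter. By (\ref{eq:ad}), $e_0$ is bounded by $\sup x$ on pairs of such $\beta$. So there are only countably many of them.
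\end{proof}

\begin{lemma}
There are clubs $E_\gamma\sub F_\gamma$, $\gamma<\omega_2$, satisfying \textup{(\ref{eq:ad})}.
\end{lemma}

\begin{proof}
Given $\seq{E_\beta}{\beta<\gamma}$, consider $\bC$ with $A=\omega_1$, $K=F_\gamma$, $x_k=k$, and $\cB$ consisting of the sets $B_\beta=E_\beta\cap e_0(\beta,\gamma)$ for $\beta<\gamma$. We verify the hypotheses of Lemma \ref{lm:C} for a model $N$ containing all these objects and $k=N\cap\omega_1$. Then Fact \ref{f:PFA} and Remark \ref{rm:U} give $E_\gamma$. Clause (a) holds because each $B_\beta$ is countable.

For (b), fix a selector $\Phi\in N$ and a finite $b\sub\gamma$. Let $x\in N$ consist of the first $\omega$ limit ordinals $\nu$ such that $\Phi(a)\sub\nu$ for all finite $a\sub\nu$, and $e_0(\beta,\gamma)<\nu$ for all $\beta\in b\cap N$.

The sets $E_\beta$ for $\beta\in b\setminus N$ do not cover $x$. Indeed, $N$ contains a maximal family as in Lemma \ref{lm:nocover}, and this family is countable, so its union is included in $N$. Choose $\nu\in x$ outside all these $E_\beta$. Since they are closed, there is $\alpha<\nu$ with $B_\beta\cap\nu\sub\alpha$ for all $\beta\in b$. Then $\Phi(\{\alpha\})\sub(\alpha,\nu)$ avoids $B_\beta$ for all $\beta\in b$.
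\end{proof}

For $\alpha<\beta<\omega_2$, define
\[
e(\alpha,\beta)=e(\beta,\alpha)=\min\bigl(E_\beta\setminus(\pi_\beta(\alpha)+1)\bigr).
\]

\begin{lemma}\label{lm:unb}
Let $a_i$, $i<\omega_1$, be pairwise disjoint finite subsets of $\omega_2$, and let $h_i<\omega_1$. Then there are $i<j$ such that $e(\alpha,\beta)>h_i$ for all $\alpha\in a_i$ and $\beta\in a_j$.
\end{lemma}

\begin{proof}
Passing to a subsequence, we may assume that all $a_i=\set{\alpha^m_i}{m<n}$ have size $n$. We may also assume that $\pi_\alpha(\beta)>h_i$ whenever $i<j$, $\alpha\in a_i$, $\beta\in a_j$ and $\beta<\alpha$, since each $i$ excludes only countably many $j$. Suppose the conclusion fails. Then for all $i<j$ there are $m<n$ and $\beta\in a_j$ with $\alpha^m_i<\beta$ and $e(\alpha^m_i,\beta)\le h_i$.

Let $N\el H(\chi)$ be countable and contain all these objects, let $\delta=N\cap\omega_1$, and let $j\ge\delta$. We claim that $\delta\in\bigcup_{\beta\in a_j}E_\beta$. If not, choose $\nu<\delta$ with $E_\beta\cap\delta\sub\nu$ for all $\beta\in a_j$. The $n^2$ sets
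\[
I_{m,\beta}=\set{i<\delta}{\alpha^m_i<\beta\text{ and }e(\alpha^m_i,\beta)<\delta}\qquad(m<n,\ \beta\in a_j)
\]
cover $\delta$. For $i\in I_{m,\beta}$ we have $\pi_\beta(\alpha^m_i)<\max(E_\beta\cap\delta)\in F_\beta$. Hence $e_0(\alpha^m_i,\alpha^m_{i'})<\nu$ for distinct $i,i'\in I_{m,\beta}$.

Thus every finite subset of $\delta$ has a partition into sets $J_{m,l}$, $m,l<n$, such that $e_0(\alpha^m_i,\alpha^m_{i'})<\nu$ for distinct $i,i'\in J_{m,l}$. By elementarity every finite subset of $\omega_1$ has such a partition, and by compactness so does $\omega_1$. One piece is uncountable, contrary to the choice of $e_0$. This proves the claim.

Now let $x$ be a countably infinite set of such ordinals $\delta$. Then $x\sub\bigcup_{\beta\in a_j}E_\beta$ for all $j\ge\sup x$, contradicting Lemma \ref{lm:nocover}.
\end{proof}

\begin{theorem}\label{th:Kurepa}
$\PFA+\neg\CC$ implies that some ccc forcing adds a Kurepa tree.
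\end{theorem}

\begin{proof}
A condition is a pair $(a,\Delta)$, where $a\sub\omega_2$ is finite and $\Delta:a\times a\to\omega_1+1$ satisfies:
\begin{itemize}
\item for each $\mu\le\omega_1$, the relation $\Delta(\alpha,\beta)\ge\mu$ is an equivalence relation on $a$;
\item $\Delta(\alpha,\beta)\le e(\alpha,\beta)$ for $\alpha\ne\beta$.
\end{itemize}
Conditions are ordered by extension. Any ordinal can be added to $a$, with $\Delta$ equal to $0$ on the new pairs of distinct points.

\begin{claim}
Let $\nu<\omega_1$, let $(a_i,\Delta_i)$ be conditions and let $\alpha_i\in a_i$, for $i<\omega_1$. Then for some $i<j$ the $i$-th and $j$-th conditions have a common extension with $\Delta(\alpha_i,\alpha_j)\ge\nu$.
\end{claim}

\begin{proof}
We may assume that the $a_i$ form a $\Delta$-system with root $a^*$. There are only countably many conditions on $a^*$, so we may assume that the $\Delta_i$ agree there. We may also assume that for $i<j$ there is a bijection $\varphi:a_i\to a_j$ which fixes $a^*$ pointwise, sends $\alpha_i$ to $\alpha_j$, and carries $\min(\Delta_i,\nu)$ to $\min(\Delta_j,\nu)$. Let $h_i\ge\nu$ be a countable bound on the countable values of $\Delta_i$. Choose $i<j$ by Lemma \ref{lm:unb} for the sets $a_i\setminus a^*$.

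Extend $\Delta_i\cup\Delta_j$ symmetrically: for $\alpha\in a_i\setminus a^*$ and $\beta\in a_j\setminus a^*$, let $\Delta(\alpha,\beta)$ be the largest of the ordinals
\[
\min\bigl(\nu,\Delta_j(\varphi(\alpha),\beta)\bigr)\quad\text{and}\quad\min\bigl(\Delta_i(\alpha,\gamma),\Delta_j(\gamma,\beta)\bigr),\ \ \gamma\in a^*.
\]
For $\mu\le\nu$, the relation $\Delta\ge\mu$ is the pullback of $\Delta_j\ge\mu$ under $\varphi\cup\mathrm{id}_{a_j}$. For $\mu>\nu$, it is the equivalence relation generated by $\Delta_i\ge\mu$ and $\Delta_j\ge\mu$, because these agree on $a^*$. On the new pairs we have $\Delta(\alpha,\beta)\le h_i<e(\alpha,\beta)$. So we have defined a condition, and $\Delta(\alpha_i,\alpha_j)\ge\nu$.
\end{proof}

By the claim, the forcing is ccc. The generic $\Delta$ gives decreasing equivalence relations $\sim_\nu$ on $\omega_2$, where $\alpha\sim_\nu\beta$ if $\Delta(\alpha,\beta)\ge\nu$. Each $\sim_\nu$, $\nu<\omega_1$, has countably many classes. Otherwise we could apply the claim to conditions deciding the terms $\alpha_i$ of an $\omega_1$-sequence of pairwise inequivalent ordinals.

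So the pairs $(\nu,[\alpha]_{\sim_\nu})$ form a tree of height $\omega_1$ with countable levels. Each $\alpha<\omega_2$ determines a cofinal branch. These branches are distinct because $\Delta(\alpha,\beta)<\omega_1$ for $\alpha\ne\beta$.
\end{proof}

Theorems \ref{th:wKH} and \ref{th:Kurepa} together prove (B).

\section{Preservation of the Guessing Model Principle by ccc forcings}\label{sec:GMP}

\subsection{Extensions of countable models and narrow systems}

The first lemma is a form of the known fact that stationary reflection implies strong versions of Chang's Conjecture (compare \cite{DS}). Reflection and extensions of this kind were used to prove tree properties by Sakai and Veli\v{c}kovi\'c \cite{SV} and by Torres-P\'erez and Wu \cite{TW}.

\begin{lemma}\label{lm:ext}
Assume $\RP$. Let $\kappa\ge\omega_2$ be regular, let $\cW$ be the set of unions of chains in $H(\kappa)$, and let $\vartheta$ be a large enough regular cardinal. Suppose $N\el H(\vartheta)$ is countable, $\kappa\in N$, and $y\in[H(\kappa)]^{\le\omega_1}$. Then there are $W\in\cW$ and a countable $N'\el H(\vartheta)$ such that
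\[
N\cup\{W\}\sub N',\qquad y\sub W,\qquad N'\cap W=N\cap H(\kappa).
\]
\end{lemma}

\begin{proof}
Let $\mu=|\cW|^+$. By a choice function we mean a function $f$ on $\cW$ with $f(W)\in W$ for all $W$. Every choice function is in $H(\mu)$. Call $a\in[H(\mu)]^\omega$ \emph{bad} if for some $y=y_a\in[H(\kappa)]^{\le\omega_1}$ no $W\in\cW$ satisfies
\begin{equation}\label{eq:W}
y\cup(a\cap H(\kappa))\sub W,\quad\text{and}\quad f(W)\in a\text{ for all choice functions }f\in a.
\end{equation}

Suppose the bad sets are stationary. Then so is the set $\mathcal S$ of bad $a$ which contain $H(\kappa)$ as an element and are closed under $a'\mapsto y_{a'}$. Let $\seq{a_i}{i<\omega_1}$ be a chain given by $\RP$ for $\mathcal S$. We may assume that $H(\kappa)\in a_0$, so $W=H(\kappa)\cap\bigcup_ia_i$ is in $\cW$. For club many $i$, we have $f(W)\in a_i$ for all choice functions $f\in a_i$. Choose such an $i$, and $j>i$, with $a_i,a_j\in\mathcal S$. Then $y_{a_i}\in a_j$, so $y_{a_i}\sub W$. Hence $W$ satisfies (\ref{eq:W}) for $a_i$ and $y_{a_i}$, a contradiction.

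So $N$ contains a club of sets which are not bad, and therefore $a=N\cap H(\mu)$ is not bad. Take $W$ satisfying (\ref{eq:W}) for $a$ and the given $y$. Let
\[
N'=\set{f(W)}{f\in N\text{ is a function on }\cW}.
\]
By the Tarski--Vaught test $N'\el H(\vartheta)$, and clearly $N\cup\{W\}\sub N'$. If $f\in N$ and $f(W)\in W$, then $f$ can be replaced by a choice function in $N$ with the same value at $W$. So $f(W)\in N$.
\end{proof}

In the lemma, $N'\cap\omega_1=N\cap\omega_1$, while the ordinal $W\cap\omega_2$ lies in $N'\setminus N$. Iterating $\omega_1$ times, we see that $\RP$ implies $\CC$.

The second lemma is Kurepa's theorem on narrow trees, stated for directed systems.

\begin{lemma}\label{lm:narrow}
Let $Y$ be a nonempty family of sets, any $\omega_1$ of which have a common superset in $Y$. For $y\in Y$, let $F(y)$ be a countable set of functions with domain $y$. Suppose no function $u$ satisfies $u\rest y\in F(y)$ for all $y\in Y$. Then there is a countable $Y_0\sub Y$ such that no function $u$ satisfies $u\rest y\in F(y)$ for all $y\in Y_0$.
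\end{lemma}

\begin{proof}
Let $F'(y)$ be the set of $u\in F(y)$ such that $u\rest z\in F(z)$ for all $z\sub y$ in $Y$. If some $F'(y)$ is empty, let $Y_0$ consist of $y$ and one offending $z$ for each $u\in F(y)$.

Suppose all $F'(y)$ are nonempty. For fixed $y$, the sets $\set{u\rest y}{u\in F'(z)}$ are nonempty and countable, and they decrease as $z\supseteq y$ increases. So they are eventually constant, with value $F''(y)$. The restriction maps $F''(z)\to F''(y)$ are onto.

There is $y$ such that these maps are injective for all $z\supseteq y$. Otherwise we find an increasing sequence $\seq{y_i}{i<\omega_1}$ for which no map $F''(y_{i+1})\to F''(y_i)$ is injective. Let $z$ be an upper bound. For each $i$, two members of $F''(z)$ agree on $y_i$ and differ on $y_{i+1}$, which is impossible as $F''(z)$ is countable.

Now any member of $F''(y)$ has a unique extension in each $F''(z)$, $z\supseteq y$. The union of these extensions contradicts the hypothesis.
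\end{proof}

\subsection{A preservation theorem}

\begin{theorem}\label{th:GMP}
$\PFA+\RP$ implies that every ccc forcing forces $\GMP$.
\end{theorem}

\begin{proof}
We begin with an outline. Suppose $d$ is approximated but not guessed. We enrich $d$ so that it obeys a local rule which no total function obeys. By Lemma \ref{lm:narrow}, every narrow system then has countably many requirements which $d$ cannot meet simultaneously. We build $\omega_1$ many increasing sequences of countable models, and at each stage we use Moore's coloring to distribute such requirements among the sequences. By Theorem \ref{th:cover}, each sequence captures $d$ with nonzero Boolean value. By the ccc, uncountably many of them do so in one generic extension. At some stage these sequences make $d$ meet all the requirements.

Fix a ccc forcing $\P$, a regular $\lambda\ge\omega_2$, and a name $\dot C$ for a club in $\mathscr P_{\omega_2}(H(\lambda))$. Let $\cN$ be a set of names for functions from $\lambda$ to $2$ such that every such function in a generic extension has a name in $\cN$. We may assume that $\cN\cap\lambda=\emptyset$. Put
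\[
Z=\lambda\cup\cN,\qquad Y=[Z]^{\le\omega_1},
\]
where $Y$ is always computed in $V$. Choose a regular $\kappa$ with $\P,Y\in H(\kappa)$, and then $\vartheta$ as in Lemma \ref{lm:ext}. Let $c$ be as in Fact \ref{f:Moore}. Let $M\el H(\chi)$ be tame for $H(\kappa)$ and contain all these objects.

If $G$ is $\P$-generic, then $M[G]\cap H(\lambda)^{V[G]}$ is an elementary submodel of $H(\lambda)^{V[G]}$ of size $\omega_1$ which belongs to $\dot C^G$. We show that it is a guessing model. Each of its elements is in bijection, inside the model, with an ordinal below $\lambda$. So it suffices to refute the following assumption:
\begin{quote}
some $p\in\P$ forces that $\dot d:\lambda\cap M\to2$, that $\dot d\rest z\in M[\dot G]$ for all countable $z\sub\lambda$ in $M$, and that no function from $\lambda$ to $2$ in $M[\dot G]$ extends $\dot d$.
\end{quote}

In a generic extension with $p\in G$, extend $d$ to $Z\cap M$. For $\dot t\in\cN\cap M$, let $d(\dot t)$ be the least $\alpha\in\lambda\cap M$ with $d(\alpha)\ne\dot t^G(\alpha)$. From now on $\dot d$ names the extended function.

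Call a partial function $u$ from $Z$ to $\lambda$ in $V[G]$ \emph{legal} if
\begin{itemize}
\item $u(\alpha)<2$ for all $\alpha\in\lambda\cap\dom(u)$;
\item if $\dot t\in\cN\cap\dom(u)$ and $\alpha=u(\dot t)\in\dom(u)$, then $u(\alpha)\ne\dot t^G(\alpha)$.
\end{itemize}
The function $d$ is legal, and a function is legal if and only if all its finite restrictions are. No legal $u$ has domain $Z$, since a name for $u\rest\lambda$ would violate the second clause.

\begin{claim}\label{cl:S}
There is $S:H(\kappa)\to[H(\kappa)]^{\le\omega}$ in $M$ such that for every $y\in Y\cap M$ there are $q\le p$ and $\tau\in S(y)$ with $q\Vdash\dot d\rest y=\tau$.
\end{claim}

\begin{proof}
We first check that $p\Vdash\dot d\rest y\in M[\dot G]$ for all $y\in Y\cap M$. Suppose $y$ is countable. Then some countable $z\sub\lambda$ in $M$ contains $y\cap\lambda$ and all possible values of $\dot d(\dot t)$ for $\dot t\in y\cap\cN$. So $d\rest y$ is definable from $d\rest z$, $y$ and $G$. If $y$ is uncountable, compose $d$ with a bijection $\omega_1\to y$ from $M$ and apply Lemma \ref{lm:omega1}. Here we use that $\RP$ implies $\CC$.

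For countable $x\in M$ we have $\bigcup(x\cap Y)\in Y\cap M$. Therefore Theorem \ref{th:cover} applies to the function $y\mapsto\code(\dot d\rest y)$ on $Y\cap M$.
\end{proof}

Call a countable $N\el H(\vartheta)$ \emph{suitable} if $\P,\lambda,Z,\kappa,S\in N$. For suitable $N$ and $y\in Y$, fix $N'=N(y)$ and $W=W(N,y)$ as in Lemma \ref{lm:ext}.

Let $\cA$ be a countable set of suitable models. In $V[G]$, let $F_\cA(y)$ be the set of legal functions with domain $y$ which extend to a function in $N(y)[G]$ for some $N\in\cA$. This set is countable. By the ccc, any $\omega_1$ members of $Y$ still have a common superset in $Y$. Since no legal function has domain $Z$, Lemma \ref{lm:narrow} applies to $F_\cA$ in $V[G]$. By the ccc again, one countable set in $V$ is forced to cover the resulting $Y_0$. So there is a sequence $\seq{y(\cA,n)}{n<\omega}$ of members of $Y$, lying in $V$, such that
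\begin{equation}\label{eq:obstr}
1_\P\Vdash\text{``no function $u$ has $u\rest y(\cA,n)\in F_\cA(y(\cA,n))$ for all $n$''.}
\end{equation}

We now define in $V$ suitable models $N^\xi_i$ for $\xi<i<\omega_1$, by recursion on $i$. Fix a suitable $N_*$, and let $N^\xi_{\xi+1}=N_*$ for all $\xi$. At limit $i$, let $N^\xi_i=\bigcup_{\xi<j<i}N^\xi_j$. Given $\cA_i=\set{N^\xi_i}{\xi<i}$, put for each $\xi<i$
\[
y^\xi_i=y(\cA_i,c(\xi,i)),\qquad N^\xi_{i+1}=N^\xi_i(y^\xi_i),\qquad W^\xi_i=W(N^\xi_i,y^\xi_i).
\]
Let $Z^\xi_i=Z\cap W^\xi_i$ and $K^\xi=\bigcup_{i>\xi}N^\xi_i$. Then $y^\xi_i\sub Z^\xi_i\in Y\cap N^\xi_{i+1}$, and $K^\xi\cap\omega_1=N_*\cap\omega_1$. The construction uses $S$, but not $p$ or $\dot d$. So we may assume that it belongs to $M$, and then so do all its terms.

By Claim \ref{cl:S}, for all $\xi<i$ some $q^\xi_i\le p$ forces $\dot d\rest Z^\xi_i\in K^\xi[\dot G]$, because $S(Z^\xi_i)\sub K^\xi$. For each $\xi$, choose $q^\xi\le p$ forcing that $q^\xi_i\in\dot G$ for uncountably many $i$. Then choose a generic $G$ containing $p$ for which
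\[
I=\set{\xi<\omega_1}{q^\xi\in G}
\]
is uncountable. We work in $V[G]$ from now on.

Let $\xi\in I$ and $y\in Y\cap K^\xi$. For all large $i$ we have $y\in N^\xi_i\cap H(\kappa)^V\sub W^\xi_i$, and hence $y\sub Z^\xi_i$. So $d\rest y\in K^\xi[G]$. By continuity and a diagonal intersection, there is a club $J\sub\omega_1$ such that
\begin{equation}\label{eq:J}
d\rest y\in N^\xi_i[G]\quad\text{whenever $i\in J$, $\xi\in I\cap i$ and $y\in Y\cap N^\xi_i$.}
\end{equation}

\begin{claim}\label{cl:next}
If $i\in J$ and $\xi\in I\cap i$, then $d\rest Z^\xi_i\in N^\xi_{i+1}[G]$.
\end{claim}

\begin{proof}
Write $W=W^\xi_i$ and $v=d\rest Z^\xi_i$. We know that $v\in K^\xi[G]$. The models $N^\xi_{i+1}[G]\el K^\xi[G]$ have the same countable ordinals. Therefore
\begin{equation}\label{eq:small}
Q\cap K^\xi[G]\sub N^\xi_{i+1}[G]\quad\text{for every $Q\in N^\xi_{i+1}[G]$ of size at most $\omega_1$.}
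\end{equation}

Let $T$ be the set of all $w:Z^\xi_i\to\lambda$ such that $w\rest z\in W[G]$ for every countable $z\sub Z$ in $W$. Then $T\in N^\xi_{i+1}[G]$. Since $W\in\cW$, the set $Z^\xi_i$ is the union of an increasing sequence of countable sets $z_\nu\in W$, $\nu<\omega_1$. The pairs $(\nu,w\rest z_\nu)$ for $w\in T$ form a tree of size at most $\omega_1$, in which distinct members of $T$ determine distinct branches of length $\omega_1$. By Theorem \ref{th:wKH}, $|T|\le\omega_1$. So by (\ref{eq:small}) it suffices to show that $v\in T$.

If $v\notin T$, then by elementarity there is a counterexample $z\in W\cap K^\xi[G]$. By (\ref{eq:small}) applied to $W$,
\[
z\in W\cap N^\xi_{i+1}[G]=W\cap N^\xi_{i+1}\sub N^\xi_i.
\]
By (\ref{eq:J}), $v\rest z=d\rest z\in N^\xi_i[G]$. By elementarity this function has a name in $N^\xi_i\cap H(\kappa)^V\sub W$. So $v\rest z\in W[G]$, a contradiction.
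\end{proof}

There is $i\in J$ with $\set{c(\xi,i)}{\xi\in I\cap i}=\omega$. Otherwise uncountably many $i\in J$ would omit the same value, contrary to Fact \ref{f:Moore}. Fix such an $i$.

Given $n<\omega$, choose $\xi\in I\cap i$ with $c(\xi,i)=n$, and let $y=y(\cA_i,n)=y^\xi_i$. By Claim \ref{cl:next}, the legal function $d\rest y$ extends to a function in $N^\xi_{i+1}[G]=N^\xi_i(y)[G]$. Thus $d\rest y(\cA_i,n)\in F_{\cA_i}(y(\cA_i,n))$ for every $n$. This contradicts (\ref{eq:obstr}).
\end{proof}

Since $\GMP$ implies $\TP(\omega_2)$ and $\neg\wKH$ (see \cite[Section 2.1]{HLS}), we obtain (A).

\begin{corollary}\label{cor:MM}
Assume $\MM$ or $\PFA^+$. Then $\GMP$, $\TP(\omega_2)$ and $\neg\wKH$ hold in every ccc forcing extension.
\end{corollary}

\section{Destructibility of the tree property over models of $\PFA$}\label{sec:TP}

We now show that $\RP$ cannot be dropped from Theorem \ref{th:GMP}, even for the tree property. We isolate a combinatorial object, show that it yields a ccc forcing which adds an $\omega_2$-Aronszajn tree, and then add the object while preserving $\PFA$.

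\subsection{Sparse systems}

A \emph{system} of length $\eta\le\omega_2$ is a sequence $\seq{C_\gamma,z_\gamma}{\gamma<\eta}$ such that
\begin{itemize}
\item $C_0=z_0=\emptyset$ and $C_{\beta+1}=z_{\beta+1}=\{\beta\}$;
\item for limit $\gamma$, the set $C_\gamma$ is a club in $\gamma$ of order type $\cf(\gamma)$;
\item if $\cf(\gamma)=\omega$ then $C_\gamma\sub z_\gamma\in[\gamma]^\omega$, and if $\cf(\gamma)=\omega_1$ then $z_\gamma=C_\gamma$.
\end{itemize}
For $\alpha<\gamma<\eta$ define by recursion
\[
f_\gamma(\alpha)=\begin{cases}\gamma&\text{if }\alpha\in z_\gamma,\\ f_{\min(C_\gamma\setminus\alpha)}(\alpha)&\text{otherwise.}\end{cases}
\]
This is a variant of the last step of Todorcevic's walk from $\gamma$ to $\alpha$ \cite{Twalks}. Note that $\alpha<f_\gamma(\alpha)\le\gamma$ and $\alpha\in z_{f_\gamma(\alpha)}$. Put
\[
B_\beta=C_\beta\cup\set{\tau<\beta}{\cf(\tau)=\omega\text{ and }f_\beta(\alpha)<\tau\text{ for cofinally many }\alpha\in z_\tau}.
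\]
Both $f_\beta$ and $B_\beta$ depend only on the system up to and including $\beta$.

\begin{definition}
A system of length $\eta$ is \emph{sparse} if for every $\gamma<\eta$ of cofinality $\omega_1$:
\begin{enumerate}[(S1)]
\item all members of $C_\gamma$ have cofinality $\omega$, and $\seq{z_\tau}{\tau\in C_\gamma}$ is $\sub$-increasing and continuous with union $\gamma$;
\item $C_\gamma\cap B_\beta$ is finite for all $\beta<\gamma$.
\end{enumerate}
\end{definition}

Clause (S1) alone is one of the setwise climbability properties of \cite{Y2} and \cite{KY}.

\begin{lemma}\label{lm:walk}
Every sparse system of length $\omega_2$ has the following properties.
\begin{enumerate}[(i)]
\item If $\beta<\gamma$, then $f_\beta$ and $f_\gamma\rest\beta$ differ on a countable set.
\item Suppose $\tau$ is a limit ordinal and $C_\beta\cap\tau$ is bounded in $\tau$ for all $\beta>\tau$. Then for each $\beta\ge\tau$, we have $f_\beta(\alpha)\ge\tau$ for all large enough $\alpha\in z_\tau$.
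\item Suppose $\cf(\sigma)=\omega_1$ and $\gamma<\omega_2$. Then $f_\gamma\rest\sigma$ takes only finitely many values above $\sigma$. Moreover, the set $T(\gamma,\sigma)$ of those $\tau\in C_\sigma\cap(\gamma+1)$ such that
\[
f_\gamma(\alpha)<\tau\text{ and }f_\gamma(\alpha)\ne f_\sigma(\alpha)\text{ for cofinally many }\alpha\in z_\tau
\]
has only finitely many limit points.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). Use induction on $\gamma$. Outside the countable set $z_\gamma\cap\beta$, the function $f_\gamma\rest\beta$ is pieced together from countably many $f_{\gamma'}$ with $\gamma'<\gamma$. Each of these agrees with $f_\beta$ on all but countably many points of their common domain.

(ii). Use induction on $\beta$. The case $\beta=\tau$ is trivial. If $\beta>\tau$, then $f_\beta(\alpha)$ is $\beta$ or $f_{\min(C_\beta\setminus\tau)}(\alpha)$ for all large $\alpha<\tau$.

(iii). Use induction on $\gamma$. If $\gamma<\sigma$, then $T(\gamma,\sigma)\sub C_\sigma\cap B_\gamma$ is finite. The case $\gamma=\sigma$ is trivial. Suppose $\gamma>\sigma$, and let $\gamma'=\min(C_\gamma\setminus\sigma)$ and $\mu=\sup(C_\gamma\cap\sigma)<\sigma$. For $\alpha<\sigma$, the value $f_\gamma(\alpha)$ is $\gamma$, or $f_{\gamma'}(\alpha)$, or at most $\mu$. The last case does not occur for $\alpha>\mu$. This gives the first assertion, and also $T(\gamma,\sigma)\setminus(\mu+1)\sub T(\gamma',\sigma)$.

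Now let $\xi\le\mu$ be a limit point of $T(\gamma,\sigma)$. Then $\xi\in C_\sigma$. Suppose $\xi\notin C_\gamma$, and let $\beta=\min(C_\gamma\setminus\xi)<\sigma$. For all large $\alpha<\xi$, the value $f_\gamma(\alpha)$ is $\gamma$ or $f_\beta(\alpha)$. So a final segment of $T(\gamma,\sigma)\cap\xi$ is included in the finite set $T(\beta,\sigma)$, which is absurd. Hence $\xi\in C_\gamma\cap C_\sigma$. This set is finite: by (S2) if $\cf(\gamma)=\omega_1$, and because $C_\gamma\cap\sigma$ is finite otherwise.
\end{proof}

\begin{theorem}\label{th:sparse}
If there is a sparse system of length $\omega_2$, then some ccc forcing adds an $\omega_2$-Aronszajn tree.
\end{theorem}

\begin{proof}
For finite $a\sub\omega_2$, write $f_a(\alpha)=\set{f_\gamma(\alpha)}{\gamma\in a,\ \gamma>\alpha}$. A condition in $\P$ is a triple $(a,L,r)$, where $a,L\sub\omega_2$ are finite and
\[
r:\set{(\alpha,v)}{\alpha\in L,\ v\in f_a(\alpha)}\to2 .
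\]
We set $(a',L',r')\le(a,L,r)$ if $a\sub a'$, $L\sub L'$, $r\sub r'$, and $r'$ is constant on $\{\alpha\}\times f_a(\alpha)$ for each $\alpha\in L'\setminus L$.

Any ordinal can be added to $a$ without changing $L$, and any ordinal can be added to $L$. The generic $r$ defines functions $t_\gamma:\gamma\to2$ by $t_\gamma(\alpha)=r(\alpha,f_\gamma(\alpha))$. A condition with $\beta<\gamma$ in $a$ forces that $t_\beta$ and $t_\gamma\rest\beta$ agree outside $L$. So the finite modifications of the $t_\gamma$ form a tree of height $\omega_2$ with levels of size at most $\omega_1$. The next two claims finish the proof.

\begin{claim}
$\P$ is ccc.
\end{claim}

\begin{proof}
Let $p_i=(a_i,L_i,r_i)$ for $i<\omega_1$. We may assume that the $L_i$ form a $\Delta$-system with root $L$, that $L_i\setminus L=\set{\alpha^k_i}{k<m}$ has size $m$, and that each sequence $\seq{\alpha^k_i}{i<\omega_1}$ is strictly increasing, with supremum $\sigma_k$. Add all $\sigma_k$ to all $a_i$. Thinning out, we may assume that the $r_i$ are pairwise compatible as functions. Put
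\begin{align*}
V^k_i&=f_{a_i}(\alpha^k_i)\setminus\{f_{\sigma_k}(\alpha^k_i)\},\\
I(\gamma,k)&=\set{i<\omega_1}{\alpha^k_i<\gamma\text{ and }f_\gamma(\alpha^k_i)\in V^k_i}.
\end{align*}
Each $I(\gamma,k)$ is countable. This is clear for $\gamma<\sigma_k$, and follows from Lemma \ref{lm:walk}(i) otherwise. Also, an ordinal $v>\sigma_k$ lies in $V^k_i$ for only countably many $i$, since for these $i$ the ordinal $\alpha^k_i$ is in the countable set $z_v\cap\sigma_k$. So after thinning out again and reindexing, we may assume:
\begin{enumerate}
\item $j\notin I(\gamma,k)$ whenever $i<j$, $\gamma\in a_i$ and $k<m$;
\item each $v>\sigma_k$ lies in $V^k_i$ for at most one $i$.
\end{enumerate}

It suffices to find $i<j$ such that $i\notin I(\gamma,k)$ for all $\gamma\in a_j$ and $k<m$. Indeed, then $f_{a_j}(\alpha^k_i)\cap V^k_i=\emptyset$. So we can give all pairs in $\{\alpha^k_i\}\times f_{a_j}(\alpha^k_i)$ the color $r_i(\alpha^k_i,f_{\sigma_k}(\alpha^k_i))$ without contradicting $r_i$. By (1) we can do the same with $i$ and $j$ exchanged. This defines a common extension of $p_i$ and $p_j$.

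For limit $\delta$, let $\tau^k_\delta=\sup_{i<\delta}\alpha^k_i$. By (S1) there is a club $E$ of limit ordinals $\delta<\omega_1$ such that for all $k<m$ and $i<\delta$,
\[
\tau^k_\delta\in C_{\sigma_k},\qquad\alpha^k_i\in z_{\tau^k_\delta},\qquad V^k_i\cap\sigma_k\sub\tau^k_\delta .
\]
Fix $\gamma$ and $k$. For $i\in I(\gamma,k)$ we have $f_\gamma(\alpha^k_i)\ne\sigma_k$, since otherwise $\alpha^k_i\in z_{\sigma_k}$ and $f_{\sigma_k}(\alpha^k_i)=\sigma_k$ too. By (2) and Lemma \ref{lm:walk}(iii), $f_\gamma(\alpha^k_i)<\sigma_k$ for all but finitely many $i\in I(\gamma,k)$. Hence, if $I(\gamma,k)\cap\delta$ is cofinal in $\delta\in E$, then $\tau^k_\delta\in T(\gamma,\sigma_k)$. By Lemma \ref{lm:walk}(iii), the set of such $\delta$ has order type less than $\omega^2$.

Choose $j$ with $\otp(E\cap j)\ge\omega^2$. Since $\omega^2$ is indecomposable, there is $\delta\in E\cap j$ such that $I(\gamma,k)\cap\delta$ is bounded in $\delta$ for all $\gamma\in a_j$ and $k<m$. Any large enough $i<\delta$ is as required.
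\end{proof}

\begin{claim}
$\P$ forces that the tree has no cofinal branch.
\end{claim}

\begin{proof}
Suppose $p$ forces that $\dot t:\omega_2\to2$ and that each $\dot t\rest\gamma$ is a finite modification of $\dot t_\gamma$. For $\gamma$ of cofinality $\omega_1$, choose $p_\gamma=(a_\gamma,L_\gamma,r_\gamma)\le p$ with $\gamma\in a_\gamma$ which decides this finite set of differences. By Lemma \ref{lm:walk}(ii), every large enough $\alpha_\gamma\in C_\gamma$ satisfies
\[
\alpha_\gamma\notin L_\gamma,\qquad f_{a_\gamma}(\alpha_\gamma)\cap\gamma=\emptyset,\qquad p_\gamma\Vdash\dot t(\alpha_\gamma)=\dot t_\gamma(\alpha_\gamma).
\]
By Fodor's lemma and the ccc, there are $\gamma<\gamma'$ such that $\alpha_\gamma=\alpha_{\gamma'}=\alpha$, $a_\gamma\sub\gamma'$, and $p_\gamma,p_{\gamma'}$ are compatible. By restricting, we get a common extension with first two coordinates $a_\gamma\cup a_{\gamma'}$ and $L_\gamma\cup L_{\gamma'}$.

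The sets $f_{a_\gamma}(\alpha)\sub\gamma'$ and $f_{a_{\gamma'}}(\alpha)$ are disjoint. Add $\alpha$ to the second coordinate, with color $0$ on the first set and color $1$ on the second. The result extends both $p_\gamma$ and $p_{\gamma'}$, and it forces $\dot t_\gamma(\alpha)\ne\dot t_{\gamma'}(\alpha)$. This is a contradiction.
\end{proof}
\end{proof}

\subsection{Adding a sparse system}

The proof of the next theorem follows the pattern of Beaudoin's proof \cite{Beaudoin} that $\PFA$ is consistent with a nonreflecting stationary subset of $\omega_2$. Here the nonreflecting set $D$ is what allows us to secure (S2).

\begin{theorem}\label{th:con}
Assume $\PFA$. There is a forcing extension in which $\PFA$ holds and there is a sparse system of length $\omega_2$.
\end{theorem}

\begin{proof}
A condition in $\bS$ consists of a sparse system of some length $\eta+1<\omega_2$ and a set $D\sub\eta+1$ of ordinals of cofinality $\omega$, such that $D\cap C_\gamma=\emptyset$ for all $\gamma\le\eta$ of cofinality $\omega_1$. We call $\eta$ the \emph{top} of the condition. The order is end-extension.

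Suppose the union of a countable descending sequence of conditions has limit length $\tau$. We get a lower bound with top $\tau$ from any ladder $C_\tau$, any countable $z_\tau$ with $C_\tau\sub z_\tau\sub\tau$, and either decision on whether $\tau\in D$. In particular, $\bS$ is $\sigma$-closed.

\begin{claim}
Let $\eta_0<\eta<\omega_2$. Every condition with top $\eta_0$ has an extension with top $\eta$ and the same $D$, in which $C_\beta\cap\eta_0=\emptyset$ for all $\beta\in(\eta_0,\eta]$.
\end{claim}

\begin{proof}
Use induction on $\eta$. The successor case is trivial. If $\cf(\eta)=\omega$, extend along a ladder above $\eta_0$ and take a lower bound.

Suppose $\cf(\eta)=\omega_1$. Take a chain $\seq{N_\xi}{\xi<\omega_1}$ in $H(\omega_2)$ with $\eta_0,\eta\in N_0$, and let $\tau_\xi=\sup(N_\xi\cap\eta)$. Build a descending sequence of conditions with tops $\tau_\xi$, using the induction hypothesis at $0$ and at successor steps, and lower bounds at limits. At each step, arrange at the top that $z_{\tau_\xi}=N_\xi\cap\eta$, that $\tau_\xi\notin D$, and that $C_{\tau_\xi}\sub z_{\tau_\xi}$ consists of successor ordinals above $\eta_0$. Finally, let $C_\eta=\set{\tau_\xi}{\xi<\omega_1}$.

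Only (S2) at $\eta$ needs checking, and it is trivial for $\beta<\tau_0$. Fix $\xi$. We have $C_\beta\cap\tau_\xi=\emptyset$ for all $\beta\in(\tau_\xi,\tau_{\xi+1})$. So by induction on $\beta\in[\tau_\xi,\tau_{\xi+1})$, we get $f_\beta(\alpha)\ge\tau_\xi$ for all $\alpha\in z_{\tau_\xi}$. Since $z_{\tau_\zeta}\sub z_{\tau_\xi}$ for $\zeta\le\xi$, it follows that $B_\beta\cap C_\eta\sub\{\tau_\xi\}$.
\end{proof}

So $\bS$ adds a sparse system of length $\sigma=\omega_2^V$ and a set $D\sub\sigma$. If $N\el H(\chi)$ is countable, the union of an $N$-generic descending sequence has length $\tau=\sup(N\cap\sigma)$. It has a lower bound with $z_\tau=N\cap\sigma$, and we may choose whether $\tau\in D$. It follows that $\set{z_\tau}{\tau\in D}$ is stationary in $[\sigma]^\omega$ in $V[\bS]$. Note also that each $\tau\in D$ satisfies the hypothesis of Lemma \ref{lm:walk}(ii), and so, by the same proof, its conclusion.

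Let $\dot\Q$ be an $\bS$-name for a proper forcing. In $V[\bS*\dot\Q]$, let $\bC$ be the forcing of Section \ref{sec:C} for
\[
A=\sigma,\quad K=\set{\tau<\sigma}{\cf(\tau)=\omega}\setminus D,\quad x_\tau=z_\tau,\quad\cB=\set{B_\beta}{\beta<\sigma}.
\]

\begin{claim}
$\bS*\dot\Q*\dot\bC$ is proper.
\end{claim}

\begin{proof}
Let $N\el H(\chi)$ be countable and contain the iteration and a given condition. Let $\tau=\sup(N\cap\sigma)$. Extend the first coordinate to an $N$-generic condition with $z_\tau=N\cap\sigma$ and $\tau\notin D$. Then extend the second coordinate to get an $(N,\bS*\dot\Q)$-generic condition, and let $H$ be a generic filter containing it. We have $N[H]\cap\sigma=z_\tau$. It suffices to verify the hypotheses of Lemma \ref{lm:C} for $N[H]$ and $k=\tau$. Clause (a) holds since $B_\beta\sub\beta$.

For (b), fix a selector $\Phi\in N[H]$ and a finite $b\sub\sigma$. Since $\Q$ is proper, $\set{z_\rho}{\rho\in D}$ is still stationary. So there is $\tau^*\in D\cap N[H]$ above $b\cap\tau$ such that
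\[
z_\rho\cup\{\rho\}\sub z_{\tau^*}\quad\text{for all finite $a\sub z_{\tau^*}$ and all $\rho\in\Phi(a)$.}
\]
Note that $\tau^*\notin b$. By Lemma \ref{lm:walk}(ii), we can choose $\alpha\in z_{\tau^*}$ above $b\cap\tau^*$ such that for all $\beta\in b\setminus\tau^*$, we have $C_\beta\cap\tau^*\sub\alpha$ and $f_\beta\ge\tau^*$ on $z_{\tau^*}\setminus\alpha$. Then $\alpha\in N[H]$. Every $\rho\in\Phi(\{\alpha\})$ satisfies $\alpha<\rho<\tau^*$ and $z_\rho\sub z_{\tau^*}$. Hence $\rho\notin B_\beta$ for all $\beta\in b$.
\end{proof}

By Remark \ref{rm:U}, the iteration adds an increasing sequence $\seq{\dot\tau_\xi}{\xi<\omega_1}$ in $K$ with the following properties. The sets $z_{\dot\tau_\xi}$ are increasing and continuous with union $\sigma$, and each $B_\beta$ contains only finitely many $\dot\tau_\xi$.

Let $s\in\bS$, and let $\dot O_\zeta$, $\zeta<\omega_1$, be $\bS$-names for dense subsets of $\dot\Q$. Apply Fact \ref{f:PFA}(i) to the iteration below $s$. We get a model $M$ containing all these objects and an $M$-generic filter $g$. Let $\gamma=M\cap\omega_2$. The union of the first coordinates of $g$ is a sparse system of length $\gamma$.

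Let $\tau_\xi<\gamma$ be the value of $\dot\tau_\xi$ decided by $g$. By $M$-genericity, $g$ also decides:
\begin{itemize}
\item for each $\alpha<\gamma$, some $\xi$ with $\alpha\in z_{\tau_\xi}$;
\item for each limit $\xi$ and $\alpha\in z_{\tau_\xi}$, some $\xi'<\xi$ with $\alpha\in z_{\tau_{\xi'}}$;
\item for each $\beta<\gamma$, the finite set of $\xi$ with $\tau_\xi\in B_\beta$.
\end{itemize}
Since $\tau_\xi=\sup z_{\tau_\xi}$, the set $C_\gamma=\set{\tau_\xi}{\xi<\omega_1}$ is a club in $\gamma$. It avoids $D$ and satisfies (S1) and (S2). So we obtain a condition $s^*\le s$ with top $\gamma$ which extends all first coordinates of $g$. It forces that the second coordinates of $g$ generate a filter on $\dot\Q$ meeting every $\dot O_\zeta$. Hence $\PFA$ holds in $V[\bS]$.

Finally, take $\dot\Q$ trivial and put $\omega_1$ given dense open subsets of $\bS$ into $M$. Then $s^*$ lies in all of them. So $\bS$ adds no $\omega_1$-sequences of ordinals, and $\sigma=\omega_2$ in $V[\bS]$.
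\end{proof}

Theorems \ref{th:sparse} and \ref{th:con} together prove (C).

\section{Applications}\label{sec:appl}

The approachability property $\AP(\omega_2)$ says that there are countable sets $a_\alpha\sub\omega_2$ for $\alpha<\omega_2$ and a club $C\sub\omega_2$ with the following property. Every $\gamma\in C$ of cofinality $\omega_1$ has a cofinal subset of order type $\omega_1$ whose proper initial segments all lie in $\set{a_\alpha}{\alpha<\gamma}$. The existence of a special $\omega_2$-Aronszajn tree implies $\AP(\omega_2)$ (see \cite{Cummings}). Gitik and Krueger \cite{GK} showed that $\sigma$-centered forcings preserve $\neg\AP(\omega_2)$. Under $\PFA$ this extends to all ccc forcings, which is (D).

\begin{theorem}\label{th:AP}
$\PFA$ implies that every ccc forcing forces $\neg\AP(\omega_2)$.
\end{theorem}

\begin{proof}
Suppose $\P$ is ccc and $p\Vdash\AP(\omega_2)$. Let $M\el H(\chi)$ be tame for $H(\omega_2)$ and contain $\P$ and names for the witnesses. The ordinal $\gamma=M\cap\omega_2$ has cofinality $\omega_1$, and $p$ forces it into the club. So $p$ forces that some $\dot x$ is cofinal in $\gamma$, has order type $\omega_1$, and has all its proper initial segments in $M[\dot G]$.

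Theorem \ref{th:cover} applies to $\dot d(\beta)=\otp(\dot x\cap\beta)$, $\beta<\gamma$. Let $S\in M$ be the resulting function. There is $\nu<\omega_1$ such that $S(\beta)\cap\omega_1\sub\nu$ for unboundedly many $\beta<\omega_2$. By elementarity this holds for unboundedly many $\beta<\gamma$. By the ccc, there is $\beta_0<\gamma$ with $p\Vdash\dot d(\beta_0)\ge\nu$. For such a $\beta$ in $(\beta_0,\gamma)$ we get $p\Vdash\dot d(\beta)\notin S(\beta)$, a contradiction.
\end{proof}

Mohammadpour \cite{Moh} showed that Martin's Axiom with a large continuum is consistent with $\neg\wKH$, answering a question from \cite{HLS}. From the stronger assumption of $\MM$ we can replace $\neg\wKH$ by $\GMP$.

\begin{corollary}
Assume $\MM$, and let $\lambda=\lambda^{<\lambda}$ be uncountable. Then some ccc extension satisfies $\MA+2^\omega=\lambda+\GMP$, and $\GMP$ holds in all its further ccc extensions.
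\end{corollary}

\begin{proof}
Use the standard ccc iteration for $\MA+2^\omega=\lambda$. A two-step iteration of ccc forcings is ccc, so Corollary \ref{cor:MM} applies to all the extensions in question.
\end{proof}

\section{Open questions}\label{sec:open}

\begin{enumerate}[(1)]
\item Does $\PFA+\CC$ imply that $\TP(\omega_2)$ holds in all ccc extensions? The proof of Theorem \ref{th:GMP} builds $\omega_1$ many Chang substructures which interact at every stage, and $\CC$ alone does not seem to provide them. More generally, is there a reflection principle which does for $\TP(\omega_2)$ what $\CC$ does for $\neg\wKH$ in (B)?

\medskip

\item Does the conclusion of Theorem \ref{th:AP} follow from $\GMP$ alone?

\medskip

\item Is it consistent that the principle $\GMP_{\omega_3}$ of \cite{HLS} holds in every extension by a $\sigma$-closed $\omega_2$-cc forcing? Our proof depends on $\OCA$ and on properness, and we do not know what should replace them.
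\end{enumerate}

\begin{thebibliography}{99}

\bibitem{AS} U.~Abraham and S.~Shelah, \emph{On the intersection of closed unbounded sets}, J. Symbolic Logic \textbf{51} (1986).

\bibitem{AK} D.~Asper\'o and J.~Krueger, \emph{Parametrized Measuring and Club Guessing}, Fund. Math. \textbf{249} (2020).

\bibitem{Beaudoin} R.~E. Beaudoin, \emph{The proper forcing axiom and stationary set reflection}, Pacific J. Math. \textbf{149} (1991).

\bibitem{Cummings} J.~Cummings, \emph{Notes on singular cardinal combinatorics}, Notre Dame J. Form. Log. \textbf{46} (2005).

\bibitem{DS} P.~Doebler and R.~Schindler, \emph{$\Pi_2$ consequences of BMM + NS$_{\omega_1}$ is precipitous and the semiproperness of stationary set preserving forcings}, Math. Res. Lett. \textbf{16} (2009).

\bibitem{FMS} M.~Foreman, M.~Magidor and S.~Shelah, \emph{Martin's Maximum, saturated ideals, and non-regular ultrafilters. I}, Ann. of Math. \textbf{127} (1988).

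\bibitem{GK} M.~Gitik and J.~Krueger, \emph{Approachability at the second successor of a singular cardinal}, J. Symbolic Logic \textbf{74} (2009).

\bibitem{HLS} R.~Honzik, C.~Lambie-Hanson and \v{S}.~Stejskalov\'a, \emph{Indestructibility of some compactness principles over models of PFA}, arXiv:2208.02684.

\bibitem{HS} R.~Honzik and \v{S}.~Stejskalov\'a, \emph{Indestructibility of the tree property}, J. Symb. Log. \textbf{85} (2020).

\bibitem{Jech} T.~Jech, \emph{Set theory}, third millennium edition, Springer, 2003.

\bibitem{JS} R.~B. Jensen and K.~Schlechta, \emph{Results on the generic Kurepa hypothesis}, Arch. Math. Logic \textbf{30} (1990).

\bibitem{KY} B.~K\"onig and Y.~Yoshinobu, \emph{More on setwise climbability properties}, arXiv:2503.20236.

\bibitem{KS} J.~Krueger and \v{S}.~Stejskalov\'a, \emph{A strongly non-saturated Aronszajn tree without weak Kurepa trees}, arXiv:2506.06878.

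\bibitem{LS} C.~Lambie-Hanson and \v{S}.~Stejskalov\'a, \emph{Almost Kurepa Suslin trees and destructibility of the Guessing Model Property}, arXiv:2603.10539.

\bibitem{Moh} R.~Mohammadpour, \emph{Martin's Axiom and Weak Kurepa Hypothesis}, arXiv:2411.04835.

\bibitem{MooreL} J.~T. Moore, \emph{A solution to the L space problem}, J. Amer. Math. Soc. \textbf{19} (2006); section numbers refer to arXiv:math/0501524.

\bibitem{Neeman} I.~Neeman, \emph{Forcing with sequences of models of two types}, Notre Dame J. Form. Log. \textbf{55} (2014).

\bibitem{SV} H.~Sakai and B.~Veli\v{c}kovi\'c, \emph{Stationary reflection principles and two cardinal tree properties}, J. Inst. Math. Jussieu \textbf{14} (2015).

\bibitem{Tpart} S.~Todorcevic, \emph{Partition problems in topology}, Contemp. Math. 84, Amer. Math. Soc., 1989.

\bibitem{Twalks} S.~Todorcevic, \emph{Walks on ordinals and their characteristics}, Birkh\"auser, 2007.

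\bibitem{TW} V.~Torres-P\'erez and L.~Wu, \emph{Strong Chang's Conjecture and the tree property at $\omega_2$}, Topology Appl. \textbf{196} (2015).

\bibitem{Unger} S.~Unger, \emph{Fragility and indestructibility of the tree property}, Arch. Math. Logic \textbf{51} (2012).

\bibitem{Vel} B.~Veli\v{c}kovi\'c, \emph{Forcing axioms and stationary sets}, Adv. Math. \textbf{94} (1992).

\bibitem{VW} M.~Viale and C.~Weiss, \emph{On the consistency strength of the proper forcing axiom}, Adv. Math. \textbf{228} (2011).

\bibitem{Woodin} W.~H. Woodin, \emph{The axiom of determinacy, forcing axioms, and the nonstationary ideal}, de Gruyter, 1999.

\bibitem{Y1} Y.~Yoshinobu, \emph{Operations, climbability and the proper forcing axiom}, Ann. Pure Appl. Logic \textbf{164} (2013).

\bibitem{Y2} Y.~Yoshinobu, \emph{The $*$-variation of the Banach--Mazur game and forcing axioms}, arXiv:1503.06703.

\end{thebibliography}

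\end{document}
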